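\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Cdim}{\operatorname{Cdim}}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{On the conformal dimension of Dehn fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the behavior of the Ahlfors regular conformal dimension under group-theoretic Dehn filling. To every relatively hyperbolic pair we attach a finite critical exponent, and we prove that it is upper semicontinuous under filling. Together with the filled peripheral groups, it bounds the conformal dimension of all long hyperbolic fillings. We show that the bound is the exact limit for nonuniform rank one lattices and for polygons of finite groups. In particular, an $m$-gon of finite groups with trivial face group and edge groups of order $q\geq3$ has conformal dimension tending to $1+\log(q-1)/\log(m-1)$ as the girth of its links tends to infinity, whatever the vertex groups.
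\end{abstract}
\maketitle
\begin{quote}
\footnotesize\textsc{Keywords}: conformal dimension, Dehn filling, relatively hyperbolic group, combinatorial modulus, polygon of groups.
\end{quote}
\tableofcontents

\section{Introduction}

This article is concerned with the boundaries of groups obtained by Dehn filling. Let $G$ be a finitely generated group, hyperbolic relative to a finite family $\cP=\{P_i\}$ of proper subgroups. Given normal subgroups $N_i\lhd P_i$, the associated \emph{Dehn filling} is the pair
$$\bar G=G/\langle\!\langle\textstyle\bigcup_iN_i\rangle\!\rangle,\qquad \bar\cP=\{\bar P_i\},\quad \bar P_i=P_i/N_i .$$
A property holds for \emph{all sufficiently long} fillings if it holds whenever the $N_i$ avoid a suitable finite subset of $G\setminus\{1\}$. Osin \cite{Os} and Groves and Manning \cite{GM} proved that a sufficiently long filling is hyperbolic as soon as the $\bar P_i$ are.

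The \emph{Ahlfors regular conformal dimension} $\Cdim Z$ of a metric space is the infimum of the dimensions of the Ahlfors regular metrics quasisymmetric to the given one. It is a variant of an invariant of Pansu \cite{Pa}. For a hyperbolic group $H$ we write $\Cdim H$ for that of $\partial H$ with a visual metric, and we set $\Cdim H=0$ if $H$ is elementary. This is a quasi-isometry invariant, and $H$ has a proper affine isometric action on $\ell^p$ for every $p>\max\{1,\Cdim H\}$ \cite{Bo16}.

The problem we consider is to control $\Cdim\bar G$ as the filling gets longer. Groves, Manning and Sisto \cite{GMS} began the general study of the boundaries $\partial\bar G$, whose topology can be very different from that of the Bowditch boundary of $(G,\cP)$; see also \cite{FM}. To our knowledge it was not known whether $\Cdim\bar G$ stays bounded, even when $G$ is free and the $\bar P_i$ are finite. The Cayley graphs of the fillings are not uniformly hyperbolic. Their cusped spaces are, but the boundaries of these are not uniformly doubling when some $P_i$ has exponential growth. The closest result is due to Cavallucci \cite{Cav}, who proved upper semicontinuity of the conformal dimension along uniformly quasi-self-similar sequences, and continuity for actions of bounded codiameter. Dehn fillings satisfy neither hypothesis.

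In Section \ref{sec:exp} we define a critical exponent $Q(G,\cP)\geq1$, which depends only on the topological action of $G$ on the Bowditch boundary. Our first result holds for arbitrary peripheral subgroups.

\begin{theorem}[Semicontinuity]\label{main}
The exponent $Q(G,\cP)$ is finite. For every $\eps>0$, all sufficiently long fillings satisfy $Q(\bar G,\bar\cP)\leq Q(G,\cP)+\eps$, and those which are hyperbolic satisfy
$$\Cdim\bar G\leq\max\left\{Q(G,\cP)+\eps,\ \max_i\Cdim\bar P_i\right\}.$$
\end{theorem}

In particular, a single $p$ gives proper actions on $\ell^p$ for all long fillings with finite $\bar P_i$. We then show that the bound is the exact limit in two opposite situations. In the first one the cusps are virtually nilpotent.

\begin{theorem}[Lattices]\label{lattice}
Let $\mathbb H$ be a rank one symmetric space of noncompact type, other than the hyperbolic plane, and let $Q_0=\Cdim\partial\mathbb H$. Let $G$ be a nonuniform lattice of $\mathbb H$, and let $\cP$ represent its maximal parabolic subgroups. For every $\eps>0$, all sufficiently long hyperbolic fillings satisfy $|\Cdim\bar G-Q_0|\leq\eps$.
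\end{theorem}

Here $Q_0$ is $n-1$, $2n$, $4n+2$ or $22$ for the real, complex, quaternionic and octonionic hyperbolic spaces \cite{Pa}.

In the second situation the cusps have exponential growth. Let $A_i$, $i\in\mathbb Z/m$, be finite groups of orders $q_i\geq3$, with $m\geq3$. Set
\begin{equation}\label{parent}
G=A_1*\dots*A_m,\qquad P_i=A_i*A_{i+1}.
\end{equation}
The long fillings with finite $\bar P_i$ are the fundamental groups of $m$-gons of finite groups with trivial face group, edge groups $A_i$, and links of large girth.

\begin{theorem}[Polygons of groups]\label{polygon}
Let $s>0$ be the solution of
$$\sum_{i=1}^m\frac1{1+(q_i-1)^s}=1 .$$
Then $Q(G,\cP)=1+1/s$. For every $\eps>0$, all sufficiently long fillings with finite $\bar P_i$ satisfy $|\Cdim\bar G-(1+1/s)|\leq\eps$.
\end{theorem}

If all the $q_i$ are equal to $q$, the limit is $1+\log(q-1)/\log(m-1)$. No expansion is required of the links. For $m=3$ the theorem applies to the extended $q$-fold triangle groups of Lubotzky, Manning and Wilton \cite{LMW}, which include Kazhdan groups, and the limit is $1+\log_2(q-1)$. Bourdon computed the conformal dimension of Fuchsian buildings \cite{Bo97,Bo00}, but the links of thick ones have bounded girth. For general polygonal complexes with bipartite links, Bourdon and Kleiner \cite{BK15} obtained the upper bound $1+\log(q-1)/\log(m-3)$ when $m\geq5$. The number $1+\log(q-1)/\log(m-1)$ appears in their work as an exponent of the relative $\ell^p$-cohomology of a tree-like complex. Lower bounds have mostly come from round trees, as in \cite{Ma,FGLS}.

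We do not prove a lower bound for general pairs. We do not know whether $\max\{1,\Cdim\bar G\}$ always tends to $Q(G,\cP)$ along long fillings with finite $\bar P_i$.

The upper bound rests on the theorem of Carrasco Piaggio \cite{Ca}, also obtained by Keith and Kleiner, which turns weights of small $p$-mass into a metric of dimension at most $p$. Our weights live on the group, and each one records a way of cutting a large chain of the boundary into translates of large chains. A single finitely supported weight of mass less than one can be iterated. Since it only sees a bounded part of the group, it survives in long fillings. The use of several scales at once comes from Pansu's coarse modulus \cite{Pa} and from Eriksson-Bique \cite{EB}. The iteration is a form of the sub-multiplicativity of \cite{BK13,Ca}, and a finite-scale criterion is also the source of semicontinuity in \cite{Cav}.

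\subsection{Outline of the paper}
Section \ref{sec:exp} introduces the exponent, compares it with the conformal dimension, and ends with the proof of Theorem \ref{main}. In Section \ref{sec:lat} we show that removing small balls around the parabolic points of $\partial\mathbb H$ costs little conformal dimension, which gives Theorem \ref{lattice}. In Section \ref{sec:pol} we prove Theorem \ref{polygon}, by constructing random loops which pass through the filled cusps.

\subsection{Notation and known facts}
We write $f\lesssim g$ if $f\leq Cg$ for a constant $C$, and $p'=p/(p-1)$. Hyperbolic spaces are proper and geodesic, with a base point $o$, and $|v|=d(o,v)$. We take the hyperbolicity constant $\delta\geq1$ large enough that the following hold, for points of the space or of its boundary:
$(x|y)_v\geq\min\{(x|z)_v,(z|y)_v\}-\delta$; $(x|z)_v\geq d(v,x)-\delta$ if $x\in[v,z)$; and $(z|z')_v\leq\delta$ if $v\in(z,z')$. In particular,
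\begin{equation}\label{stable}
(x|y)_v\leq A\ \text{ and }\ (x|x')_v,\ (y|y')_v>A+2\delta\quad\Longrightarrow\quad(x'|y')_v\leq A+2\delta .
\end{equation}
From $(z|z')_v=(z|z')_o+|v|-(z|v)_o-(z'|v)_o+O(\delta)$ we also get
\begin{equation}\label{annulus}
(z|v)_o\geq|v|-C\ \text{ and }\ (z|z')_o\leq|v|+C\quad\Longrightarrow\quad(z|z')_v\leq3C+O(\delta).
\end{equation}

Let $X$ be the cusped space of $(G,\cP)$, that is, a Cayley graph with a combinatorial horoball attached to each peripheral coset \cite{GM}. It is hyperbolic, and its base point is $1$. Its boundary is the Bowditch boundary, with one isolated point added for each finite peripheral coset. Let $\bar X$ be the cusped space of a filling. We use the following facts, for which we refer to \cite[Section 2]{GMS}, \cite[Proposition 2.3]{AGM} and \cite{Tr}.
\begin{enumerate}
\item[(F1)] There is $\delta$ such that $X$, and $\bar X$ for all sufficiently long fillings, are $\delta$-hyperbolic.
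\item[(F2)] Given $R$, for all sufficiently long fillings the map $X\to\bar X$ is an isometry between the vertex sets of the closed balls of radius $R$ about $1$.
\item[(F3)] If $G$ is itself hyperbolic, the $P_i$ are quasiconvex. There is then a continuous equivariant map $\pi:\partial G\to\partial X$ whose fibers with more than one point are the translates of the limit sets of the infinite $P_i$. By quasiconvexity, only finitely many fibers have diameter above a given positive number.
\end{enumerate}

\section{A critical exponent for boundary actions}\label{sec:exp}

\subsection{Chains and weights}
Let $G$ act by homeomorphisms on a compact metric space $Z$, and cocompactly on the space $Z^{(2)}$ of pairs of distinct points. A \emph{window} is a relatively compact set $O\subset Z^{(2)}$ such that the translates of its interior cover $Z^{(2)}$. Any relatively compact subset of $Z^{(2)}$ is contained in a window, and is covered by finitely many translates of any given window.

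A \emph{chain} is a sequence $(z_0,\dots,z_N)$ in $Z$. Its \emph{mesh} is $\max_id(z_i,z_{i+1})$, and it \emph{spans} $O$ if $(z_0,z_N)\in O$. Subchains $(z_a,\dots,z_b)$ are \emph{non-overlapping} if the open intervals $(a,b)$ are disjoint.

\begin{definition}[Modulus of a pair of windows]
A finitely supported function $\rho:G\to\mathbb R_+$ is \emph{$(O,O')$-admissible} if every chain of sufficiently small mesh spanning $O$ has non-overlapping subchains spanning $g_1O',\dots,g_kO'$, where $\sum_j\rho(g_j)\geq1$. The $g_j$ need not be distinct. For $p\geq1$, let $M_p(O,O')$ be the infimum of $\sum_g\rho(g)^p$ over these functions.
\end{definition}

\begin{lemma}[Zero-one law]\label{zeroone}
If $M_p(O,O)<1$ for one window, then $M_r$ vanishes on all pairs of windows for all $r\geq p$. This is the case for $p$ large enough.
\end{lemma}
\begin{proof}
If $O\subset FO'$ with $F$ finite, then $\mathbf 1_F$ is admissible, so $M_p$ is finite. Let $\rho_1$ be $(O,O')$-admissible and $\rho_2$ be $(O',O'')$-admissible. The finitely many maps $a^{-1}$ with $\rho_1(a)>0$ are uniformly continuous. Hence $g\mapsto\max_{ab=g}\rho_1(a)\rho_2(b)$ is $(O,O'')$-admissible, and
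\begin{equation}\label{submult}
M_p(O,O'')\leq M_p(O,O')\,M_p(O',O'').
\end{equation}
So $M_p(O,O)<1$ forces $M_p(O,O)=0$, and then $M_p\equiv0$. Since admissible functions can be truncated at $1$, we have $M_r\leq M_p$.

Let $t>0$ be a lower bound for the distance on $O$. A chain of mesh less than $t/6$ spanning $O$ splits into two subchains, each with ends at least $t/3$ apart. Choose a finite set $F$ such that $FO$ contains all pairs at distance at least $t/3$. Then $\frac12\mathbf 1_F$ is $(O,O)$-admissible, and $2^{-p}\#F<1$ for large $p$.
\end{proof}

\begin{definition}[The critical exponent]
We set $Q(G,Z)=\inf\{p\geq1:M_p\equiv0\}$ and $Q(G,\cP)=Q(G,\partial X)$.
\end{definition}

We apply this to $Z=\partial Y$, where $G$ acts properly and isometrically on a hyperbolic space $Y$, either cocompactly or cocompactly outside an invariant family of disjoint horoballs. We call such an action \emph{geometrically finite}. There is then $D$ such that every geodesic line passes within $D$ of the orbit $Go$. Moreover, for all but countably many $z$, the ray $[o,z)$ passes within $D$ of infinitely many orbit points. By \eqref{stable},
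$$O_A=\{(z,z'):(z|z')_o\leq A\}$$
is a window for $A\geq D+3\delta$. For a cusped space we can take $D=0$, because a combinatorial horoball contains no geodesic line. We write $|g|=|go|$.

\subsection{Comparison with the conformal dimension}
Consider a geometrically finite action on $Y$. Let $\theta$ be an Ahlfors $\alpha$-regular metric on $\partial Y$, quasisymmetric to a visual metric $d$ comparable to $a^{-(\cdot|\cdot)_o}$. Fix a large constant $C_0$ and set $U_g=\{z:(z|go)_o\geq|g|-C_0\}$. We only consider those $g$ for which $U_g\neq\emptyset$.

\begin{lemma}\label{balls}
There are $\theta$-balls $B_g\supset U_g$, of radii $r_g$, and a constant $A$ such that
\begin{enumerate}
\item[(i)] $\sum_gr_g^p<\infty$ for every $p>\alpha$;
\item[(ii)] if $z\in B_g$ and $z'\notin2B_g$, then $(z,z')\in gO_A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Pick $z_g\in U_g$. Then $U_g$ lies in a $d$-ball $B'_g$ of center $z_g$ and radius $Ca^{-|g|}$. Let $r_g=2\diam_\theta B'_g$ and $B_g=B_\theta(z_g,r_g)$. The boundary is uniformly perfect, so quasisymmetry gives $\diam_dB_g\lesssim a^{-|g|}$, and $r_g\lesssim a^{-c|g|}$ for some $c>0$ \cite[Chapters 10 and 11]{He}. If $z\in B_g$, then $go$ is at bounded distance from $[o,z)$. By properness, the balls with $n\leq|g|<n+1$ have uniformly bounded overlap, and so the sum of their $r_g^\alpha$ is bounded independently of $n$. This proves (i).

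In (ii), we have $\theta(z,z'')\leq2\theta(z,z')$ for all $z''\in B'_g$. Hence $d(z,z')\gtrsim\diam_dB'_g\gtrsim a^{-|g|}$, and \eqref{annulus} applies.
\end{proof}

\begin{proposition}\label{easy}
For a geometrically finite action, $Q(G,\partial Y)\leq\max\{1,\Cdim\partial Y\}$.
\end{proposition}
\begin{proof}
Let $\theta$ be as above and $p>\max\{1,\alpha\}$. Enlarge $A$ so that $O_A$ is a window, and let $t>0$ be a lower bound for $\theta$ on $O_A$. Choose a finite set $F\subset G$ such that $r_g<t/10$ off $F$, and such that $\rho(g)=31r_g/t$ satisfies $\sum_{g\notin F}\rho(g)^p<1$. It suffices to show that the restriction of $\rho$ to some finite subset of $G\setminus F$ is $(O_A,O_A)$-admissible.

Otherwise, exhaust $G\setminus F$ by finite sets, and choose a chain $c_n$ of mesh less than $1/n$ for which the $n$-th restriction fails. A subsequence converges in the Hausdorff sense to a continuum $E$ with $\diam_\theta E\geq t$. The balls $B_g$, $g\notin F$, which meet $E$ cover all but countably many of its points. By the $5r$-covering lemma, there is a subfamily such that the $3B_g$ are disjoint and the $15B_g$ still cover these points. Thus $\sum30r_g\geq t$, and $\sum_{g\in I}\rho(g)\geq1$ for a finite part $I$ of the subfamily.

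For large $n$ and each $g\in I$, the chain $c_n$ meets $B_g$ and is not contained in $2B_g$. So it has a subchain in $3B_g$ with one end in $B_g$ and the other outside $2B_g$. These subchains are disjoint and span the sets $gO_A$, a contradiction.
\end{proof}

For the converse we use one implication of \cite[Theorem 1.2]{Ca}. Let $W$ be compact, doubling and uniformly perfect, and let $a>1$. Let $V_n$ be a maximal $a^{-n}$-separated subset, and let $G_n$ be the graph joining the points of $V_n$ at distance at most $\lambda a^{-n}$, where $\lambda$ is a large constant. The \emph{$p$-modulus} of a family of paths of $G_n$ is the infimum of $\sum\sigma^p$ over the weights $\sigma\geq0$ which give each of them length at least $1$. The degrees being bounded, weights on vertices and weights on edges give comparable moduli. We use edges, counted with multiplicity along a path.

\begin{theorem}[Carrasco Piaggio]\label{carrasco}
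For $x\in V_i$, let $\Gamma_k(x)$ be the family of paths of $G_{i+k}$ from $B(x,a^{-i})$ to the complement of $B(x,2a^{-i})$. If the $p$-modulus of $\Gamma_k(x)$ tends to zero as $k\to\infty$, uniformly in $i$ and $x$, then $\Cdim W\leq p$.
\end{theorem}

\begin{proposition}\label{hyp}
If $G$ is a non-elementary hyperbolic group, then $Q(G,\partial G)=\max\{1,\Cdim G\}$.
\end{proposition}
\begin{proof}
Let $p>Q(G,\partial G)$; we must show that $\Cdim G\leq p$. We work in a Cayley graph, with a visual metric of parameter $a$. By \eqref{annulus}, there is a window $O=O_A$ such that all the paths of $\Gamma_k(x)$, $x\in V_i$, span $vO$, where $v\in[1,x)$ and $|v|=i$. Choose an $(O,O)$-admissible $\rho$ with $\sum\rho^p\leq1/2$, supported in the ball of radius $k_0$.

Fix $n$, and let $m(v)<\infty$ be the $p$-modulus of the paths of $G_n$ which span $vO$. The image of a path of $G_n$ under $v^{-1}$ has mesh $\lesssim a^{|v|-n}$. So there is $R$, independent of $n$, such that the admissibility of $\rho$ applies to it when $|v|\leq n-R$. If $\sigma_w$ is an optimal weight for $m(w)$, then $\max_g\rho(g)\sigma_{vg}$ is a competitor for $m(v)$. Therefore
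\begin{equation}\label{contract}
m(v)\leq\tfrac12\max_{|g|\leq k_0}m(vg)\qquad\text{if }|v|\leq n-R .
\end{equation}
A path spanning $vO$ has an end in $\{z:(1|z)_v\leq A+\delta\}$, a set of diameter $\lesssim a^{-|v|}$. Giving weight $1$ to the edges which meet this set, we find $m(v)\leq K$ for $|v|\geq n-R$, with $K$ independent of $n$. Applying \eqref{contract} at a maximum of $m$ on the ball of radius $n-R$, we see that $m\leq K$ everywhere. By induction, $m(v)\leq2^{-j}K$ whenever $|v|\leq n-R-jk_0$. Taking $n=i+k$, we obtain the hypothesis of Theorem \ref{carrasco}.
\end{proof}

\subsection{Collapsing the peripheral limit sets}

\begin{proposition}\label{fibers}
If $G$ is hyperbolic, and also hyperbolic relative to $\cP$, then
$$\Cdim G\leq\max\left\{Q(G,\cP),\ \max_i\Cdim P_i\right\}.$$
\end{proposition}
\begin{proof}
We may assume $G$ non-elementary. Let $p$ exceed the right-hand side, and let $\pi$ be as in (F3). Fix windows $O$ of $\partial G$ and $O_0$ of $\partial X$, and a lower bound $t>0$ for the distance on $O$. Let $W_1,\dots,W_k$ be the fibers of diameter at least $t$. Each $W_j$ is the boundary of a conjugate $H_j$ of some $P_i$. If $W_j$ is infinite, fix a window $O_j$ for the action of $H_j$ on it which contains all its pairs at distance at least $t/2$. Let $O'$ be a window of $\partial G$ which contains $(\pi\times\pi)^{-1}(O_0)$ and a neighborhood of the closure of each $O_j$, $j\geq1$. By \eqref{submult} and Proposition \ref{hyp}, it suffices to prove $M_p(O,O')=0$.

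Let $\eps>0$. If $W_j$ is infinite, Proposition \ref{easy} gives an $(O_j,O_j)$-admissible $\rho_j$ on $H_j$ with $\sum\rho_j^p<\eps$. If $W_j$ is finite, set $\rho_j=0$. For $\eta$ small enough, $\rho_j$ satisfies the admissibility condition, with target $O'$, for every chain of mesh less than $\eta$ which spans $O$ and lies in the $\eta$-neighborhood of $W_j$. Indeed, in the first case one replaces each point of the chain by a nearest point of $W_j$, and in the second case there is no such chain.

The chains which span $O$ and lie in none of these neighborhoods have images under $\pi$ of diameter at least some $t'>0$. Otherwise a Hausdorff limit of such chains would be contained in a fiber, hence in some $W_j$, which is absurd. So each of them has a subchain whose image spans the window $O_0'=O_0\cup\{d\geq t'\}$. Choose an $(O_0',O_0)$-admissible $\rho_0$ with $\sum\rho_0^p<\eps$. Since $\pi$ is equivariant and uniformly continuous, $\max_{0\leq j\leq k}\rho_j$ is $(O,O')$-admissible. Its $p$-mass is less than $(k+1)\eps$.
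\end{proof}

\subsection{Proof of Theorem \ref{main}}
Finiteness is part of Lemma \ref{zeroone}. By Proposition \ref{fibers}, it remains to show that for $p>Q(G,\cP)$, all sufficiently long fillings satisfy $Q(\bar G,\bar\cP)\leq p$. We may assume $\cP\neq\emptyset$. Let $\delta$ be as in (F1).

There is $C\geq\delta$ such that every vertex $x$ of $X$ admits $z\in\partial X$ with $(x|z)_1\geq|x|-C$. Indeed, $x$ lies on a vertical ray of a horoball. There are finitely many orbits of such rays, and each ray is at bounded distance from a geodesic line. One of the two ends of that line is a suitable $z$.

Choose an $(O_{11\delta},O_{3\delta})$-admissible $\rho$ with $\sum\rho^p<1$. Let it be supported in the ball of radius $k$ of $X$, and let it apply to all chains with $(z_i|z_{i+1})_1\geq R_0$, where $R_0\geq0$. Fix an integer $R>R_0+C+k+11\delta$, and consider a filling which satisfies (F1), and (F2) for this $R$. Then $\rho$ descends to a function on $\bar G$ with the same mass. We claim that this function is $(O_{7\delta},O_{7\delta})$-admissible on $\partial\bar X$.

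Let $(\bar z_i)_{i=0}^N$ be a chain of $\partial\bar X$ with $(\bar z_0|\bar z_N)_1\leq7\delta$ and $(\bar z_i|\bar z_{i+1})_1\geq R$. Let $\bar x_i$ be the vertex at distance $R$ on a ray $[1,\bar z_i)$. Let $x_i$ be its lift to the ball of $X$, and choose $z_i\in\partial X$ with $(x_i|z_i)_1\geq R-C$. By (F2), corresponding Gromov products of the $x_i$ and of the $\bar x_i$ agree, for all base vertices in the balls. Hence $(z_i|z_{i+1})_1\geq R-C-5\delta\geq R_0$. Applying \eqref{stable} once in each space gives $(z_0|z_N)_1\leq11\delta$.

So there are non-overlapping intervals $[a_j,b_j]$, and elements $g_j$ of the support of $\rho$, with $(z_{a_j}|z_{b_j})_{g_j}\leq3\delta$ and $\sum_j\rho(g_j)\geq1$. The products $(x_i|z_i)_{g_j}$ and $(\bar x_i|\bar z_i)_{\bar g_j}$ are at least $R-C-k$. Two more applications of \eqref{stable} give $(\bar z_{a_j}|\bar z_{b_j})_{\bar g_j}\leq7\delta$. This proves the claim, and Lemma \ref{zeroone} gives $Q(\bar G,\bar\cP)\leq p$.\qed

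\section{Fillings of rank one lattices}\label{sec:lat}

Normalize $\mathbb H$ to have maximal sectional curvature $-1$. Then $Z=\partial\mathbb H$ carries a metric $d$, comparable to $e^{-(\cdot|\cdot)_o}$, which is Ahlfors $Q_0$-regular and $Q_0$-Loewner \cite{Pa,HK}. Fix an invariant family of disjoint horoballs $H_\xi$, centered at the parabolic points, whose complement is cocompact and contains $o$. Set $h_\xi=e^{-d(o,H_\xi)}\leq1$. For $\xi\neq\xi'$ we have
\begin{equation}\label{ford}
d(\xi,\xi')\gtrsim\min\{h_\xi,h_{\xi'}\}.
\end{equation}
Otherwise the two rays from $o$ would be within distance $1$ of each other at a time when both are at depth at least $2$ in their horoballs. For $\kappa>0$ let
$$Z_\kappa=Z\setminus\bigcup_\xi B(\xi,\kappa h_\xi).$$

\subsection{Continua avoiding the cusps}
Fix $p\in(1,Q_0)$. In this subsection, modulus means analytic $Q_0$-modulus. Recall that the curves joining $B(x,r)$ to the complement of $B(x,Tr)$, $T\geq2$, have modulus $\lesssim(\log T)^{1-Q_0}$ \cite[Chapter 7]{He}. Together with the Loewner property, this gives constants $c\in(0,1/2]$, $L\geq3$ and $r_0\leq1$ such that, for $x\in Z$ and $r\leq r_0$:
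\begin{enumerate}
\item[(L1)] the curves in $B(x,r)$ of diameter at least $r/2$ have modulus at least $c$;
\item[(L2)] if $E,F\subset B(x,3r)$ are continua of diameter at least $r/2$, the curves in $B(x,Lr)$ of diameter at least $cr$ which meet both have modulus at least $c$.
\end{enumerate}
For (L2), pass to subcontinua whose diameters and mutual distance are comparable to $r$, and discard the curves which leave $B(x,Lr)$. We set $\Lambda=2L+4$, and we decrease $r_0$ so that $2\Lambda r_0<\diam Z$.

\begin{lemma}\label{cheap}
Given $\eps>0$ and $N$, the following holds for all small enough $\lambda>0$. Let $\Gamma$ be a family of curves of diameter at least $cr$, with modulus at least $c$. Let $w\geq0$ be a function on a $\lambda r$-separated set $V$, and let $F$ be a set of at most $N$ points. Then some $\gamma\in\Gamma$ satisfies
$$d(\gamma,F)\geq\Lambda\lambda r\qquad\text{and}\qquad\sum_{x\in V,\ d(x,\gamma)\leq\lambda r}w(x)\leq\eps\|w\|_p .$$
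\end{lemma}
\begin{proof}
We may assume $\|w\|_p=1$. For $\tau>0$, let $F'=F\cup\{w>\tau\}$, so that $\#F'\leq N+\tau^{-p}$. The curves of $\Gamma$ which come within $\Lambda\lambda r$ of $F'$ have modulus $\lesssim(N+\tau^{-p})(\log\lambda^{-1})^{1-Q_0}$. For the remaining curves which violate the second inequality, the density
$$\frac1{\eps\lambda r}\sum_{x\in V\setminus F'}w(x)\mathbf 1_{B(x,3\lambda r)}$$
is admissible. These balls have bounded overlap, so those curves have modulus $\lesssim\eps^{-Q_0}\tau^{Q_0-p}$. Choosing first $\tau$ and then $\lambda$ small, we make the sum of the two moduli less than $c$.
\end{proof}

The next proof combines the scale-by-scale concatenation of curves of \cite{BoK,BK13} with the avoidance strategy familiar from Schmidt's game \cite{Sc}.

\begin{proposition}\label{jarnik}
There is $\kappa>0$ such that $Z_\kappa$ contains a nondegenerate continuum and has no quasisymmetric embedding into an Ahlfors regular space of dimension less than $p$.
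\end{proposition}
\begin{proof}
Let $\lambda\leq1/\Lambda$, to be fixed below, and put $r_j=r_0\lambda^j$ and $\kappa=r_0\lambda^2$. The sets $\Xi_j=\{\xi:r_{j+2}<\kappa h_\xi\leq r_{j+1}\}$, $j\geq0$, cover the parabolic points, and $h_\xi>r_j$ on $\Xi_j$. By \eqref{ford}, a ball of radius $(L+1)r_j$ contains at most $N$ points of $\Xi_j$, where $N$ does not depend on $\lambda$ or $j$.

Let $\mu$ be any finite measure on $Z$. Choose maximal $r_j$-separated sets $V_j$, and put $w_j(x)=\mu(B(x,3\Lambda r_j))^{1/p}$ on $V_j$. Starting from $K_0=Z$, we construct continua $K_j$. Write
$$V_j'=\{x\in V_j:d(x,K_j)\leq r_j\},\qquad\ell_j=\sum_{x\in V'_j}w_j(x).$$
For $x\in V'_j$ choose a curve $\gamma_x$ as in (L1), with $r=r_j$. For $x,y\in V_j'$ with $d(x,y)\leq2r_j$, choose a curve as in (L2) joining $\gamma_x$ to $\gamma_y$. We make each choice by Lemma \ref{cheap}, with $w_{j+1}$ and $\Xi_j$ restricted to $B(x,(L+1)r_j)$. Let $K_{j+1}$ be the union of all these curves. It is connected because $K_j$ is. It lies within Hausdorff distance $(L+1)r_j$ of $K_j$, and $d(K_{j+1},\Xi_j)\geq\Lambda r_{j+1}$.

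The balls defining the restricted function $w_{j+1}$ have bounded overlap and lie in $B(x,3\Lambda r_j)$, so its norm is $\lesssim w_j(x)$. Each $x$ accounts for a bounded number of curves. Thus $\ell_{j+1}\leq C\eps\ell_j$, with $C$ independent of $\lambda$ and $\mu$. We now fix $\eps=1/(2C)$, and $\lambda$ as in the lemma. Note that $\kappa$ does not depend on $\mu$.

The $K_j$ converge to a continuum $K$, which is within Hausdorff distance $2(L+1)r_j$ of $K_j$. Hence $K$ is nondegenerate, and $d(K,\Xi_j)\geq2r_{j+1}$, so $K\subset Z_\kappa$. For $x\in V'_j$ let $y_x\in K$ be a nearest point. The balls $B_x=B(y_x,2\Lambda r_j)$ cover $K$, and $B_x\subset B(x,3\Lambda r_j)$. Therefore
\begin{equation}\label{cover}
\sum_{x\in V'_j}\mu(B_x)^{1/p}\leq\ell_j\longrightarrow0 .
\end{equation}

Suppose now that there is an embedding as in the statement, and let $\theta$ be the induced metric on $Z_\kappa$. For each $n\geq0$, put mass $2^{-np}$ at each point of a maximal $2^{-n}$-separated subset of $(Z_\kappa,\theta)$. The sum $\mu$ of these measures is finite, and it gives mass $\gtrsim r^p$ to every $\theta$-ball of radius $r\leq\diam_\theta Z_\kappa$. By quasisymmetry, $B_x\cap Z_\kappa$ contains a $\theta$-ball of radius comparable to its $\theta$-diameter. Since $K$ is connected, \eqref{cover} gives $\diam_\theta K=0$, a contradiction.
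\end{proof}

\subsection{Proof of Theorem \ref{lattice}}
There is an equivariant quasi-isometry $X\to\mathbb H$ \cite{HH}. So $Q(G,\cP)\leq Q_0$ by Proposition \ref{easy}. A hyperbolic quotient of a virtually nilpotent group is elementary, and Theorem \ref{main} gives the upper bound.

For the lower bound, let $p$ and $\kappa$ be as in Proposition \ref{jarnik}. Let $\mathcal C$ be the union of the rays from $o$ to $Z_\kappa$, a quasiconvex set with boundary $Z_\kappa$. If $[o,z)$ reaches depth $t$ in $H_\xi$, then $d(z,\xi)\lesssim e^{-t}h_\xi$. So $\mathcal C$ enters the horoballs to bounded depth, and it is at finite Hausdorff distance from $So$ for some $S\subset G$. The set $S$ is quasiconvex in $X$: geodesics of $X$ between its points stay within bounded distance of $S$.

This has two consequences. First, the word metric satisfies $d_G\lesssim d_X$ on $S$. Second, by (F2), the images of these geodesics in $\bar X$ are local geodesics on any prescribed scale, if the filling is long enough. By (F1) they are then quasigeodesics with uniform constants. Since $d_{\bar X}\leq d_{\bar G}\leq d_G$, the map $(S,d_X)\to\bar G$ is a quasi-isometric embedding. It induces a quasisymmetric embedding $Z_\kappa\to\partial\bar G$ \cite{BS}, and so $\Cdim\bar G\geq p$.\qed

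\section{Polygons of finite groups}\label{sec:pol}

Let $(G,\cP)$ be as in \eqref{parent}. The $P_i$ form an almost malnormal family of quasiconvex subgroups of a virtually free group, so the pair is relatively hyperbolic \cite{Bow}. Put
$$\beta_i=(q_i-1)^{-s},\qquad u_i=\frac{\beta_i}{1+\beta_i}.$$
By the definition of $s$ we have $\sum_iu_i=1$, and hence
\begin{equation}\label{eigen}
u_i=\beta_i\sum_{j\neq i}u_j .
\end{equation}

\subsection{The upper bound}
Let $\Sigma$ be the polygonal complex whose faces are the elements of $G$, whose edges of type $i$ are the cosets of $A_i$, and whose vertices are the cosets of the $P_i$. Let $\sigma_0$ be the face $1$. The incidence graph of faces and edges is a tree $T$, on which $G$ acts geometrically. The faces and edges containing a vertex $\xi$ form a subtree $T_\xi$. By (F3), $Z=\partial X$ is obtained from $\partial T$ by collapsing each $\partial T_\xi$ to a point, which we identify with $\xi$.

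Root $T$ at $\sigma_0$. The edges of $\sigma_0$ have generation $0$. Beyond an edge of type $i$ and generation $n$ lie $q_i-1$ faces, whose other edges have generation $n+1$. Let $\mathcal K_n$ be the graph formed by the edges of generation $n$. Thus $\mathcal K_{n+1}$ arises from $\mathcal K_n$ by replacing each edge of type $i$ with $q_i-1$ parallel arcs of $m-1$ edges. The \emph{cell} $Z_e\subset Z$ is the image of the ends of $T$ beyond $e$. The cells of generation $n$ are compact and cover $Z$, and their diameters tend to zero as $n\to\infty$. Each cell $Z_e$ contains the endpoints of $e$, and two cells of the same generation meet only in common endpoints.

\begin{proposition}\label{upper}
$Q(G,\cP)\leq1+1/s$.
\end{proposition}
\begin{proof}
If the successive edges leading to $e$ have types $i_0,\dots,i_n$, the last one being $e$, set $\ell(e)=\beta_{i_0}\cdots\beta_{i_{n-1}}u_{i_n}$. By \eqref{eigen}, each arc replacing $e$ has length $\ell(e)$. So any path of $\mathcal K_n$ between two distinct vertices of $\mathcal K_{n_0}$, $n_0\leq n$, has length at least $\ell_0=\min_{\mathcal K_{n_0}}\ell$. Let $p>1+1/s$. Again by \eqref{eigen}, the sum of $(\beta_{i_0}\cdots\beta_{i_{n-1}})^pu_{i_n}$ over the edges of $\mathcal K_n$ is multiplied at each generation by at most $\max_i(q_i-1)^{1-s(p-1)}<1$. Hence $\sum_{e\in\mathcal K_n}\ell(e)^p\to0$.

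Let $O$ be a window whose interior contains all pairs of distinct vertices of $\sigma_0$. Let $t>0$ be a lower bound for the distance on $O$, and choose $n_0$ so that the cells of generation $n_0$ have diameter less than $t/10$. Fix $n\geq n_0$. For each edge $e$ of $\mathcal K_n$ choose a face $g_e$ containing it. Choose open neighborhoods $U_\xi$ of the vertices of $\mathcal K_n$, of diameter less than $t/10$ and with disjoint closures. We take them so small that $\overline{U_\xi}$ meets only the cells of generation $n$ containing $\xi$, and that $U_\xi\times U_{\xi'}\subset g_eO$ whenever $e$ joins $\xi$ and $\xi'$.

The sets $Z_e\setminus\bigcup U_\xi$ are compact and disjoint. So a chain of small mesh stays in one cell between two consecutive visits to $\bigcup U_\xi$. Its visits therefore trace a path of $\mathcal K_n$, whose edges $e$ correspond to non-overlapping subchains spanning $g_eO$. If the chain spans $O$, this path passes through two distinct vertices of $\mathcal K_{n_0}$. Otherwise it would stay in cells of generation $n_0$ with a common point, and the ends of the chain would be less than $t$ apart. Consequently $\rho(g)=\max\{\ell(e)/\ell_0:g_e=g\}$ is $(O,O)$-admissible. Its $p$-mass tends to zero as $n\to\infty$.
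\end{proof}

\subsection{Exhausting the filled complex}
Consider a long filling with finite $\bar P_i$, and define $\bar\Sigma$ from $\bar G$ as above. The link of a vertex is the coset graph $L_i$ of $(\bar P_i;A_i,A_{i+1})$. Its girth is as large as we wish, and we assume it is at least $8$. We make the faces regular hyperbolic polygons with angles $\pi/4$. Then $\bar\Sigma$ is a CAT$(-1)$ complex on which $\bar G$ acts geometrically \cite[II.12]{BH}. It has no free face, so geodesics can be extended \cite[II.5.10]{BH}. In particular $\bar G$ is non-elementary.

An edge of type $i$ of a complex is \emph{free} if it lies in one face, and \emph{full} if it lies in $q_i$ faces. We build $\bar\Sigma$ one vertex at a time, in the manner of \cite{BB}.

\begin{lemma}\label{exhaust}
The vertices of $\bar\Sigma$ can be enumerated $x_1,x_2,\dots$ so that the following holds. Let $D_k$ be the union of $\sigma_0$ and of the faces containing one of $x_1,\dots,x_k$.
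\begin{enumerate}
\item[(i)] Every edge of $D_k$ is free or full. The link of $x_k$ in $D_{k-1}$ is a tree of diameter between $1$ and $4$.
\item[(ii)] Consider the edges of the faces of $D_k\setminus D_{k-1}$ which do not contain $x_k$. They do not belong to $D_{k-1}$, and they are free in $D_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
We construct abstract complexes $D_k$ with locally injective cellular maps to $\bar\Sigma$, starting from $\sigma_0$. We process the vertices in the order of their creation. Suppose that the link of the current vertex $x$ is a tree of diameter at most $4$. By the girth assumption, it embeds as an induced subgraph in the link $L$ of the image of $x$. Attach a new face at $x$ for each missing edge of $L$, gluing along the edges at $x$ as $L$ prescribes, and making no other identification. The map extends and remains locally injective.

All the edges at $x$ are now full, and the other new edges are free. Every new edge has a new endpoint; for $m=3$ this uses that the subgraph is induced. The link of a new vertex is an edge or a star. The link of an old vertex $y\neq x$ changes only if $xy$ was a free edge, in which case new leaves are attached to the leaf $xy$. These new leaves lead to vertices created after $y$, which are processed after $y$. So, until $y$ is processed, only the original leaves of its link get extended, and the link remains a tree of diameter at most $4$. The construction can thus be continued.

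Every vertex is eventually processed, so $\bigcup_kD_k\to\bar\Sigma$ is an isomorphism on all links. It is a covering of a simply connected complex, hence an isomorphism.
\end{proof}

\subsection{Random paths in the links}
The next lemma replaces any assumption of expansion. It uses the translation of paths which underlies the inequalities of Coulhon and Saloff-Coste \cite{CS}.

\begin{lemma}\label{bridge}
Let $p>1$. There are numbers $\eps_r\to0$ with the following property. Let $Y$ and $Y'$ be independent random vertices of a Cayley graph of a finite group. Suppose that they take their values in a common ball of radius $2r$, and that their laws have atoms at most $2^{-r}$. Then they can be joined by a random path such that $\psi(h)=\mathbb P(h\text{ is visited})$ satisfies $\|\psi\|_{p'}\leq\eps_r$.
\end{lemma}
\begin{proof}
We may center the ball at $1$. Let $R_j=2r\cdot4^j$. Put $v_0=2^r$, and for $j\geq1$ let $v_j\geq2^r$ be the cardinality of the ball of radius $R_j$. Since the group is finite, there is a least $J\geq1$ with $v_{J+1}\leq v_J^{3/2}$. Then $\log_2v_j\geq r(3/2)^{j-1}$ for $0\leq j\leq J$.

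Set $Y_0=Y$ and $Y_j=Y_{j-1}U_j$, where the $U_j$ are independent and uniform in the balls of radii $R_j$. The law of $Y_j$ has atoms at most $1/v_j$. Define $Y_j'$ in the same way, independently. For each $w$ fix a geodesic from $1$ to $w$, and join $y$ to $yw$ by its translate. Our path joins in this way
$$Y_0,\ Y_1,\ \dots,\ Y_J,\ Y'_J,\ \dots,\ Y'_1,\ Y'_0 .$$
The $l$-th vertex of the piece from $Y_j$ to $Y_{j+1}$ is the product of $Y_j$ and an independent element, so its law has atoms at most $1/v_j$. For the middle piece, $w=Y_J^{-1}Y_J'$ lies in the ball of radius $R_{J+1}$, and $w$ together with the $l$-th vertex determines $(Y_J,Y_J')$. So the atoms are at most $v_{J+1}/v_J^2\leq v_J^{-1/2}$. A measure of mass at most $1$ with atoms at most $b$ has $\ell^{p'}$-norm at most $b^{1/p}$. Thus
$$\|\psi\|_{p'}\leq2\sum_{j\geq0}(R_{j+1}+1)\,2^{-r(3/2)^{j-1}/(2p)}=:\eps_r ,$$
which tends to zero.
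\end{proof}

Let $\Lambda$ be a subtree of diameter at most $4$ of a link $L=L_i$. It has at most $N=\max_jq_j^2$ edges. Let $r\geq4$ satisfy $N\eps_r<1$, and suppose that the girth is so large that the $r$-neighborhood of $\Lambda$ is a tree. From a leaf $a$ of $\Lambda$, run a uniform non-backtracking walk of length $r$ away from $\Lambda$. Let $\phi_a(\sigma)$ be the probability that it uses the edge $\sigma$.

The line graph of $L$ is the Cayley graph of $\bar P_i$ with respect to $A_i\cup A_{i+1}$. Since all $q_j\geq3$, Lemma \ref{bridge} applies to the last edges of independent walks from two leaves $a$ and $b$. The two walks and the path given by the lemma form a connected subgraph of $L$. It contains an edge of $\Lambda$ with probability at most $N\eps_r$. Condition on the opposite event, and choose a simple path from $a$ to $b$ in this subgraph. We obtain a random path which uses no edge of $\Lambda$, and which satisfies
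\begin{equation}\label{linkpath}
\mathbb P(\sigma\text{ is used})\leq\frac{\phi_a(\sigma)+\phi_b(\sigma)+\psi_{ab}(\sigma)}{1-N\eps_r},\qquad\|\psi_{ab}\|_{p'}\leq\eps_r .
\end{equation}
For $a=b$ we take the constant path.

\subsection{Proof of Theorem \ref{polygon}}
Fix $p\in(1,1+1/s)$. Then $p'>1+s$, and so $\tau=\max_i(q_i-1)^{1+s-p'}<1$. Define the \emph{energy} of a function $c\geq0$ on the edges of $\bar\Sigma$ by $\mathcal E(c)=\sum_eu_{i(e)}c(e)^{p'}$, where $i(e)$ is the type of $e$.

\begin{lemma}\label{loops}
For all sufficiently long fillings, there are random loops $\gamma_k$, made of free edges of $D_k$ and homotopic to $\partial\sigma_0$ in $\bar\Sigma\setminus\operatorname{int}\sigma_0$, with the following property. If $c_k(e)$ is the expected number of times that $\gamma_k$ traverses $e$, then $\mathcal E(c_k)\leq1$.
\end{lemma}
\begin{proof}
Start with $\gamma_0=\partial\sigma_0$, which has energy $1$. Let $\Lambda$ be the link of $x=x_k$ in $D_{k-1}$. Each passage of $\gamma_{k-1}$ through $x$ uses two free edges $a$ and $b$, which are leaves of $\Lambda$. Draw a random path from $a$ to $b$ as in \eqref{linkpath}. Its edges are faces of $D_k\setminus D_{k-1}$. Replace the passage by the path which follows, in each of these faces in turn, the $m-2$ edges not containing $x$. This defines $\gamma_k$. The homotopy class is unchanged, and $\gamma_k$ consists of free edges of $D_k$ by Lemma \ref{exhaust}.

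Write $c=c_{k-1}$, and let $E$ be its energy on the edges at $x$. These edges disappear from the loop, and the other old edges keep their values. The value of $c_k$ on a new free edge is the expected number of uses of the unique face containing it. As a function of that face, it is at most
$$\frac{\sum_ac(a)\phi_a+\Psi}{1-N\eps_r},\qquad\text{where }\ \|\Psi\|_{p'}\leq\eps_r\sum_ac(a)\lesssim\eps_rE^{1/p'} .$$
The implied constant depends only on $m$ and the $q_i$.

To estimate the first term, consider an edge of type $i$ with value $b$. Remove this value, and give the value $b/(q_i-1)$ to all the other edges of the $q_i-1$ faces beyond it. By \eqref{eigen}, the new values have energy
$$(q_i-1)^{1-p'}\,b^{p'}\sum_{j\neq i}u_j=(q_i-1)^{1+s-p'}u_i\,b^{p'}\leq\tau\,u_i\,b^{p'} .$$
Apply this operation to the leaves of $\Lambda$, then to the resulting edges at $x$, and so on, $r$ times in all. On the edges not containing $x$, this produces the values $\sum_ac(a)\phi_a$. Their energy is therefore at most $\tau E$.

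By Minkowski's inequality, the energy of $c_k$ on the new edges is at most
$$\left(\frac{\tau^{1/p'}+C\eps_r}{1-N\eps_r}\right)^{p'}E .$$
We fix $r$, depending only on $p$, $m$ and the $q_i$, so that this is at most $E$. We then require the girth to be large enough for \eqref{linkpath}. It follows that $\mathcal E(c_k)\leq\mathcal E(c_{k-1})$.
\end{proof}

We claim that these fillings satisfy $\Cdim\bar G\geq p$. Suppose not, and let $\theta$ be an Ahlfors regular metric of dimension less than $p$ on $\partial\bar\Sigma$, quasisymmetric to a visual metric. Let $o$ be the center of $\sigma_0$. For each vertex $x$, let $z_x$ be the end of a ray from $o$ through $x$, and set $\rho(xy)=\theta(z_x,z_y)$ on the edges. We use Lemma \ref{balls}, with $C_0$ so large that $z_x\in U_g$ for every vertex $x$ of $g\sigma_0$. It shows that $\rho\in\ell^p$.

The free edges of $D_k$ leave every compact set as $k\to\infty$. By Lemma \ref{loops} and H\"older's inequality, the expected $\rho$-length $\sum_ec_k(e)\rho(e)$ of $\gamma_k$ tends to zero. So we can choose realizations $\gamma_k$ which go to infinity and for which $\diam_\theta\{z_x:x\in\gamma_k\}\to0$. Then $(x|y)_o\to\infty$ uniformly for $x,y\in\gamma_k$. For large $k$, the geodesics between points of $\gamma_k$ miss $\sigma_0$, and coning $\gamma_k$ from one of its points contracts it in $\bar\Sigma\setminus\operatorname{int}\sigma_0$. Hence $\partial\sigma_0$ bounds a cellular $2$-chain which does not involve $\sigma_0$. This gives a nonzero $2$-cycle in a contractible $2$-complex, a contradiction.

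The claim, Proposition \ref{upper} and Theorem \ref{main} give the stated convergence. Finally, the $P_i$ are residually finite, so arbitrarily long fillings with finite $\bar P_i$ exist. The claim and Theorem \ref{main} then give $Q(G,\cP)\geq1+1/s$.\qed

\end{document}
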